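# Asymptotic Completeness for Time-Periodic Many-Body Systems with Coulomb Tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for any number of quantum particles in dimension $d\ge3$, interacting through smooth time-periodic pair potentials that decay like the Coulomb potential or faster. No smallness, sign or spectral assumption is made. The main example is the many-body AC-Stark Hamiltonian with smeared charges and finite masses. The result follows from an asymptotic clustering theorem valid for arbitrary time dependence.

**Contents.** 1 Introduction. 2 Assumptions and Statement of Finite Time Results. 3 Preliminaries. 4 Proof of the Finite Time Results. 5 Asymptotic Completeness.

## 1 Introduction

The spectral theory of many-body systems in a time-periodic electric field of mean zero was developed by Møller and Skibsted [MS]. The bound states were studied further by Faupin, Møller and Skibsted [FMS]. This paper concerns all the other states, which are expected to break up into bound clusters moving apart.

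Since energy is not conserved, one must exclude that the particles draw unbounded energy from the field in an endless sequence of collisions. Skibsted [Sk] recently showed that for short-range potentials this is the only obstacle, and stated completeness for $N\ge3$ as a conjecture. We remove the obstacle for smooth potentials, and we allow Coulomb tails.

### 1.1 The Model and the Results

Consider $N\ge2$ particles in $\mathbb R^d$, $d\ge3$, with masses $\mu_i$. Let $X=\{x\in\mathbb R^{dN}:\sum\mu_ix_i=0\}$, with inner product $\sum\mu_i\,x_i\cdot y_i$. Write $p=-i\nabla=(p_1,\dots,p_N)$, so that $p_i$ is the velocity of particle $i$. Let $U(t,s)$ be the propagator on $L^2(X)$ of
$$H(t)=\tfrac12p^2+\sum_{i<j}V_{ij}(t,x_i-x_j).$$

**Condition 1.1.** The $V_{ij}$ are real, continuous, and smooth in $y$, with
$$|\partial_y^\alpha V_{ij}(t,y)|\le C_\alpha\langle y\rangle^{-1-|\alpha|}\quad\text{for all }\alpha.\tag{1.1}$$

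**Condition 1.2.** The $V_{ij}$ belong to $C^2(\mathbb R\times\mathbb R^d)$ and are $1$-periodic in $t$. The functions $\partial_tV_{ij}$ and $\langle y\rangle\nabla_y\partial_tV_{ij}$ are bounded.

For a partition $a$ of the particles into clusters, split $X=X_a\oplus X^a$ into center of mass and internal coordinates. Let $U^a$ be the internal propagator on $L^2(X^a)$, and let $I_a$ be the sum of the potentials between different clusters. The Dollard dynamics is
$$U_a^{\rm D}(t)=\exp\Big(-\tfrac i2tp_a^2-i\int_0^tI_a(s,sp_a)\,ds\Big)\otimes U^a(t,0).$$
The partition with only one cluster is included.

**Theorem 1.3.** *Suppose Conditions 1.1 and 1.2. Let $\mathcal H^a_{\rm pp}$ be the pure point subspace of $U^a(1,0)$. Then the limits*
$$\Omega_a=\operatorname*{s-lim}_{t\to\infty}U(0,t)U_a^{\rm D}(t)\quad\text{on }L^2(X_a)\otimes\mathcal H_{\rm pp}^a$$
*exist, and $L^2(X)=\bigoplus_a\operatorname{Ran}\Omega_a$.*

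Periodicity is needed only to identify the internal states.

**Theorem 1.4.** *Suppose Condition 1.1. There exists $\delta=\delta(N,d)\in(0,1)$ such that the conclusion of Theorem 1.3 holds with $\mathcal H^a_{\rm pp}$ replaced by*
$$\mathcal Z^a=\{\varphi:\ 1_{\{|x^a|\ge t^\delta\}}U^a(t,0)\varphi\to0\text{ as }t\to\infty\}.$$

**Remarks 1.5.**

1) In Theorem 1.3 every state has finite asymptotic energy, that is, $\lim_{E\to\infty}\limsup_{t\to\infty}\|1_{\{|p|>E\}}U(t,0)\psi\|=0$. For short-range potentials the Dollard correction converges, and we obtain the conjecture of [Sk] within our class.

2) The same results hold for $t\to-\infty$.

3) We do not treat local singularities, decay slower than $|y|^{-1}$, or $d\le2$. In particular, point charges are not covered.

### 1.2 The AC-Stark Model

Let $\mathcal E:\mathbb R\to X$ be continuous and $1$-periodic with mean zero, and consider
$$H_{\rm phy}(t)=\tfrac12p^2-\mathcal E(t)\cdot x+\sum_{i<j}v_{ij}(x_i-x_j),$$
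where the $v_{ij}$ obey (1.1). For $d=3$ this includes the Coulomb interaction of Schwartz class charge distributions of either sign.

Choose a periodic $c$ with $c''=\mathcal E$, let $\alpha'=|c'|^2/2$, and put $\mathcal T(t)=e^{-i\alpha}e^{ic'\cdot x}e^{-ic\cdot p}$. As in [MS, FMS], the physical propagator is $\mathcal T(t)U(t,0)\mathcal T(0)^*$, with $V_{ij}(t,y)=v_{ij}(y+c_i(t)-c_j(t))$. These potentials satisfy Conditions 1.1 and 1.2.

**Corollary 1.6.** *For all $N$, masses and field strengths, every solution of the physical Schrödinger equation is asymptotic in norm to $\mathcal T(t)\sum_aU_a^{\rm D}(t)\psi_a$, with unique $\psi_a\in L^2(X_a)\otimes\mathcal H^a_{\rm pp}$.*

### 1.3 Earlier Work and the Method

For time-independent potentials, completeness is due to Sigal and Soffer [SS1] in the short-range case and to Dereziński [De] in the long-range case. See [SS2] for clustering with Coulomb tails.

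The time-periodic two-body problem was solved in [Ya1, KY]. For $N\ge3$ there are results under strong additional assumptions [Ko, Na], for small potentials [Ya2], and for fields of nonzero mean [Ad], where the mechanism is different.

We use the convex functions of Graf [Gr] and Yafaev [Yf]. Lemma 5.3 adapts an argument from [De], and Lemma 3.2 is related to Bourgain's one-body estimate [Bo]. The idea that spreading of waves suppresses repeated collisions is familiar from weak coupling theory [IO].

The picture behind the proof is as follows. A substantial change of velocity occurs in a small region, so the fragments leave with small relative angular momentum. We call such a state a *ray*. Its direction is uncertain, so it is unlikely to meet a target moving on a straight line. Through the long-range forces, however, a target can respond to the position of the fragments and change course. We call this a *turn*. We prove by a joint induction that rays never collide again, and that only boundedly many turns can occur.

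## 2 Assumptions and Statement of Finite Time Results

**Notation.** For a set $S$ of particles, $x_S$ and $p_S$ are the position and velocity of its center of mass, and $x^S,p^S\in X^S$ are its internal variables. We put $x_{SS'}=x_S-x_{S'}$ and $x_{ij}=x_i-x_j$, and similarly for $p$. The gradient along $X^{\{i,j\}}$ is $\nabla^{ij}$. We write $a\le b$ if $a$ refines $b$.

Given a partition $b$ and a subset $S$ of one of its clusters, the *companions* of $S$ are the other particles in that cluster. We call $S$ *$r$-isolated* if its distance to its companions is at least $r$.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\bar\chi=1-\chi$. To *truncate $V_{ij}$ at $r(t)$* means to multiply it by $\bar\chi(|y|/r(t))$.

**Conventions.** Throughout, $\lambda$ is a large parameter. All time intervals, scales and norms are bounded by $\lambda^K$, for an arbitrary fixed $K$.

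Exponents denoted by $B$ or $C$ depend only on $N$ and $d$, unless a dependence on another exponent is stated. The constants in $\lesssim$ and $O(\cdot)$, and the size required of $\lambda$, may depend on all fixed data, including $K$. Each result can therefore be applied with $\lambda$ replaced by a power of $\lambda$. Errors $O(\lambda^{-\infty})$ are usually omitted. Solutions have norm $\lesssim1$ unless otherwise stated.

We identify a symbol with its Weyl quantization. The class $S(\lambda,\ell)$ is defined by
$$|\partial_x^\alpha\partial_p^\beta\Phi|\lesssim\ell^{-|\alpha|}\lambda^{|\beta|},$$
and is used only with $\ell\ge\lambda^2$. For a phase space region $\Omega$, we denote by $[\Omega]$ a smooth cutoff equal to $1$ on $\Omega$ and supported in a slightly larger region. A vector $\psi$ is *localized in $\Omega$* if $\psi=[\Omega]\psi+O(\lambda^{-\infty})$ for such cutoffs. For angular momentum we use spectral cutoffs.

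**Definition 2.1.** A *jump* is a Weyl operator $e^{i(k\cdot x-y\cdot p)}$ with $|y|\le\lambda$ and $|k|\le1/\sigma$. A dynamics is *$(b,\sigma)$-admissible* if:

1. It is generated by pair potentials, piecewise continuous in $t$, that satisfy (1.1) uniformly in $\lambda$. It may be interrupted by a bounded number of jumps.
2. If $i,j$ lie in different clusters of $b$, then
$$|\partial_y^\alpha V_{ij}(t,y)|\lesssim(\rho(t)+|y|)^{-1-|\alpha|},\qquad\text{where }\rho\ge\sigma,\quad\int\rho(t)^{-2}dt\le1/\sigma.$$

We call the pairs in (2) *weak*. The class of admissible dynamics is invariant under time reversal.

Let $F,F'$ be disjoint nonempty subsets of one cluster of $b$. Let $b^*$ be the partition into $F$, $F'$ and the remaining particles, if any. Pairs separated by $b^*$ are *cross pairs*. The common refinement $b'$ of $b$ and $b^*$ is strictly finer than $b$.

Put $Y=x_{FF'}$ and $P=p_{FF'}$. The group $SO(d)$ acts on $X$ by rotating $Y$ and fixing the orthogonal coordinates. Its generator $J$ is a multiple of $Y\wedge P$.

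**Definition 2.2.** A *$\lambda$-ray of age $\tau_0$* is a vector localized where, for some $v\ge1/\lambda$,
$$|p|\le\lambda,\quad|J|\le\lambda,\quad|P|\ge v,\quad|Y-\tau_0P|\le v\tau_0/10,\quad\operatorname{diam}(F\cup F')\le\lambda\tau_0,$$
and where $F$ and $F'$ are $\tau_0/\lambda$-isolated. A *source* is a family $(f_t)_{t\in I}$ of such rays, with the same $F,F',v,\tau_0$, such that $\tau_0\int_I\|f_t\|^2dt\le1$.

**Theorem 2.3.** *There exists $B\ge2$ with the following property. Let $U$ be $(b,\lambda^B)$-admissible. Let $(f_t)$ be a source of age $\tau_0\ge\lambda^B$ on an interval $I$ ending at $t_*$, and put $f=\int_IU(t_*,t)f_t\,dt$. Then $\|f\|\le\lambda^B$, and:*

1. *Suppose $U'$ is obtained from $U$ by truncating some cross potentials, for $t\ge t_*$, at $r(t)\le(\tau_0+t-t_*)/\lambda^B$. Then $\|(U-U')(t,t_*)f\|\le1/\lambda$ for $t\ge t_*$.*
2. *If there are no jumps, $I\subset[0,\infty)$ and $t\ge\lambda^B(\tau_0+t_*)$, then $U(t,t_*)f$ is within $1/\lambda$ of a $\lambda^B$-ray of age $t$.*

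*The same holds if $f$ is a single ray of age $\tau_0$ with $\|f\|\le2$.*

**Definition 2.4.** Let $a$ be a partition. A *$(\lambda,\sigma)$-turn relative to $a$* on $[t',t]$ is an operator $Z=\Theta\,U(t,t')\,G$. Here $\Theta,G\in S(\lambda,\sigma)$ are supported in $|p|\le\lambda$, and for some $r\ge\max\{\sigma,(t-t')/\lambda\}$:

1. Modulo $O(\lambda^{-\infty})$, $\Theta$ and $G$ are integrals of jumps against complex measures of mass at most $\lambda$.
2. On $\operatorname{supp}\Theta$, some pair separated by $a$ has $|x_{ij}|\le r$.
3. On $\operatorname{supp}G$, we have $|x_{SS'}+(t-t')p_{SS'}|\ge5r$ whenever $S,S'$ are subsets of different clusters of $a$.

Thus a turn ends in a close approach that no free center of mass motion predicted.

**Theorem 2.5.** *There exist $q$ and $B$, depending only on $N$ and $d$, with the following property. Let $b\le a$ and let $U$ be $(b,\lambda^B)$-admissible. If $Z_1,\dots,Z_q$ are $(\lambda,\lambda^B)$-turns relative to $a$ on consecutive intervals, then $\|Z_q\cdots Z_1\|\le1/\lambda$.*

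## 3 Preliminaries

### 3.1 Calculus and Convex Functions

We use the semiclassical calculus [Zw, Chapter 4], with small parameter $\lambda/\ell$. If $e\in S(\lambda,\ell)$ is supported in $\Omega$, then
$$|\langle\varphi,e\psi\rangle|\lesssim\|[\Omega]\varphi\|\,\|[\Omega]\psi\|.$$
If also $e\ge0$, the sharp Gårding inequality gives $\langle\psi,e\psi\rangle\ge-O(\lambda/\ell)\|[\Omega]\psi\|^2$.

The Heisenberg derivative of $\Phi\in S(\lambda,\ell)$ is $\dot\Phi+\sum i[V_{ij},\Phi]$, where
$$\dot\Phi=(\partial_t+p\cdot\nabla_x)\Phi.$$
For a weak pair, $\|[V_{ij},\Phi]\|\lesssim\lambda\rho^{-2}$.

For any pair, suppose that $\nabla_p^{ij}\Phi=0$ when $|x_{ij}|$ is less than a fixed multiple of $\ell$. Then $[V_{ij},\Phi]$ is a symbol of size $\lambda|x_{ij}|^{-2}$, supported in $\operatorname{supp}\nabla_p^{ij}\Phi$. To see this, split $V_{ij}$ at distance of order $\ell$. The near part commutes with $\Phi$ modulo $O(\lambda^{-\infty})$, and the far part belongs to the calculus.

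**Lemma 3.1.** *On each of the spaces $X$, $X^D$ and $X^b$ there is a smooth convex function $g$ with the following properties, for the pairs and partitions belonging to that space.*

1. *$g(x)-x^2/2$ is bounded with all derivatives.*
2. *$\nabla^{ij}g=0$ where $|x_{ij}|\le1$.*
3. *$g(x_c)\le g(x)$ for every partition $c$.*
4. *$g-x^2/2$ is locally invariant under translations of $S$ whenever $S$ is sufficiently far from the other particles.*

*Proof.* Following [Gr, DG], mollify $\frac12\max_a(x_a^2+A^{N-\#a})$ with a kernel of small support. Here $A$ is a large constant.

A maximizing $a$ has $|x^a|^2\le A^{N-\#a}$. This gives (1) and (4). If $|x_{ij}|\le2$ and $a$ separates $i$ from $j$, then joining their clusters increases the expression, for large $A$. This gives (2). By (2), $\nabla g(x_c)\in X_c$, so (3) follows from convexity. ∎

Put $g_w=w^2g(\cdot/w)$. For large $R$, define $m$ on $X^D$ by $g(Rx/m)=R^2/2$. Being a Minkowski functional, $m$ is convex and homogeneous of degree one. It is comparable to $|x|$, and $\nabla^{ij}m=0$ where $|x_{ij}|\le m/R$.

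Let $M=\dot m=\nabla m\cdot p$. Differentiating the defining equation twice gives
$$\dot M=\frac{R^2\,z\cdot g''(y)z}{m\;y\cdot\nabla g(y)}\ge0,\qquad y=\frac{Rx}m,\quad z=p-\frac{Mx}m.\tag{3.1}$$

Join particles at distance at most $m/R$. The vector $\nabla m\in X^D$ is bounded, and has equal entries on each connected component. Consequently:
$$\text{if }|M|\ge u,\text{ then two components }S,S'\text{ have }|p_{SS'}|\gtrsim u.\tag{3.2}$$
We write $m_D$ and $M_D$ when $R$ is a fixed large constant.

### 3.2 A Bound on the Momentum

Call $\kappa\in C^\infty(X)$ *adapted* if $\nabla^{ij}\kappa=0$ near $\{\xi_i=\xi_j\}$ for each pair. Any cutoff can be made adapted, with an arbitrarily small change of its support, by composing it with $\nabla g_w$ for a small constant $w$.

**Lemma 3.2.** *For an admissible dynamics:*

1. *$\|1_{\{|p|\ge2\lambda\}}U(t,s)1_{\{|p|\le\lambda\}}\|=O(\lambda^{-\infty})$.*
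2. *$\int\|\langle x_{ij}\rangle^{-1}\kappa(p/\lambda)\psi_t\|^2dt\lesssim1/\lambda$ for every solution $\psi$ and every $\kappa\in C_c^\infty(\{\xi_i\ne\xi_j\})$.*

*Proof.* We may work between jumps, since the argument allows any constant greater than $1$ in place of $2$. Write $\kappa$ for $\kappa(p/\lambda)$. Let $Y_{ij}(\kappa)$ be the integral in (2), and let $Z(\kappa)=\sup_t\|\kappa\psi_t\|^2$.

If $\kappa$ is adapted and has compactly supported gradient, then
$$[V_{kl},\kappa]=\lambda^{-1}\tilde\kappa\langle x_{kl}\rangle^{-1}O(1)\langle x_{kl}\rangle^{-1}\tilde\kappa+O(\lambda^{-\infty}).\tag{3.3}$$
Here $\tilde\kappa=1$ near $\operatorname{supp}\nabla^{kl}\kappa$, and $\tilde\kappa$ is supported away from $\{\xi_k=\xi_l\}$. Hence
$$Z(\kappa)\lesssim\|\kappa\psi_s\|^2+\lambda^{-1}\sum Y_{kl}(\tilde\kappa).$$

Suppose in addition that $\kappa$ is compactly supported in $\{e\cdot\xi_{ij}>0\}$ for a unit vector $e$. The observable $\kappa\arctan(e\cdot x_{ij})\kappa$ then gives
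$$\lambda Y_{ij}(\kappa)\lesssim Z(\kappa)+\lambda^{-1}\sum Y_{kl}(\tilde\kappa).$$
Any compact set avoiding $\{\xi_i=\xi_j\}$ is covered by finitely many such cutoffs.

Start from the trivial bounds $Z\lesssim1$ and $Y_{ij}\lesssim\lambda^K$. Iterating the second inequality proves (2). For (1), take $\psi_s$ supported in $|p|\le\lambda$ and all cutoffs supported in $|\xi|>1$. Each iteration of the two inequalities then gains a power of $\lambda$. ∎

By (1) and the usual maximal velocity estimate, solutions localized in $|p|\le\lambda$ propagate with speed $\lesssim\lambda$, modulo $O(\lambda^{-\infty})$.

### 3.3 Fast Pairs

Two disjoint subsets $S,S'$ of a cluster of $b$ form a *fast pair at scale $r$* if both are $r/\lambda$-isolated and
$$\operatorname{diam}(S\cup S')\le\lambda r,\qquad|p_{SS'}|\ge1/\lambda.$$
Let $\mathcal R(r,\lambda)$ be the region where $|p|\le\lambda$ and such a pair exists. For a solution $\psi$, put
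$$\mathcal N(\Omega,r;\psi)=r^{-1}\int\|[\Omega]\psi_t\|^2dt.$$

**Lemma 3.3.** *There exists $C$ such that $\mathcal N(\mathcal R(r,\lambda),r;\psi)\le\lambda^C$ whenever $r\ge\lambda^C$ and the dynamics is $(b,\lambda^C)$-admissible.*

*Proof.* By Lemma 3.2 we may assume that $\psi$ is localized in $|p|\lesssim\lambda$.

Define $\mathcal R_n(r,\lambda)$ by adding the requirement that $S\cup S'\subset D$, where $D$ lies in the same cluster, $|D|\ge n$ and $\operatorname{diam}D\le\lambda r$. Then $\mathcal R_2=\mathcal R$ and $\mathcal R_{N+1}=\emptyset$. We use downward induction on $n$.

Apart from points of $\mathcal R_{n+1}(r,\lambda^4)$, we need only consider $\lambda^3r$-isolated sets $D$ with $|D|=n$. Define $m$ and $M$ on $X^D$ with $R=\lambda^3$, and put $u=\lambda^{-7}$.

**Step I: $|M|\ge u$.** Let $\Omega$ be the region where $M\ge u$, $m\ge r/\lambda^2$ and $D$ is $\lambda m$-isolated. Consider
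$$\Phi=h(m)\,\bar\chi(2M/u)\prod_k\bar\chi\big(4|x_k-x_D|/(\lambda m)\big),$$
where $k$ runs over the companions of $D$. Here
$$h(0)=0,\qquad h'(m)=m^{-1}\bar\chi(2\lambda^2m/r)\chi(m/\lambda^K).$$
Thus $h=O(\log\lambda)$.

By (3.1), the first two factors contribute a nonnegative term to $\dot\Phi$. It is at least $u/m$ on $\Omega\cap\{m\le\lambda^K\}$. The derivative of the product is $O(\lambda^C/m)$. By (3.2) it is supported in regions $\mathcal R_{n+1}(r',\lambda^C)$ with $r'$ comparable to $m$, to which the induction hypothesis applies.

The weak forces contribute $O(1)$ in total. The other forces and the Gårding errors are $O(\lambda^C/(rm))$, supported in a region $\Omega'$ obtained from $\Omega$ by changing constants. Hence
$$\int\|m^{-1/2}[\Omega]\psi_t\|^2dt\lesssim\lambda^C+\frac{\lambda^C}r\int\|m^{-1/2}[\Omega']\psi_t\|^2dt.$$
The part $m\ge\lambda^K$ is trivially bounded. If $r$ exceeds a large enough power of $\lambda$, finitely many iterations bound the left side by $\lambda^C$. The case $M\le-u$ follows by time reversal.

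**Step II: $|M|\le u$.** Let $\zeta$ be a cutoff for the given $S,S',D$, depending on the velocities only through $p_{SS'}$. On its support Lemma 3.1 (4) applies to $S$ and $S'$ at the point $y$ in (3.1). Therefore $z\cdot g''(y)z\gtrsim|z_{SS'}|^2$, and $\dot M\gtrsim\lambda^{-3}/r$ where $|M|\le u$.

Moreover $\dot\zeta=O(\lambda^2/r)$. The observable $\zeta\arctan(M/u)$, together with Step I, gives
$$\mathcal N(\mathcal R_n,r;\psi)\lesssim\lambda^C+\lambda^{-2}\mathcal N(\mathcal R_n',r;\psi),$$
where $\mathcal R_n'$ differs from $\mathcal R_n$ by constants. Iteration completes the proof. ∎

### 3.4 Lumps

Fix scales $\ell_2,\dots,\ell_{N+1}$ with $\ell_{n+1}\ge\lambda\ell_n$. For each subset $D$ of a cluster of $b$ with $|D|\ge2$, put $\theta_D=\chi(m_D/\ell_{|D|})$. Given $x$, mark each $D$ independently with probability $\theta_D(x)$.

If two marked sets meet, their union is marked. The maximal marked sets and the remaining singletons therefore form a random partition $c\le b$. We call its clusters *lumps*, and denote its distribution by $\pi_c(x)$. A lump of $n\ge2$ particles has diameter $\lesssim\ell_n$. A lump of $n\ge1$ particles has distance $\gtrsim\ell_{n+1}$ to its companions.

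We need the following observation.

**(F)** Suppose two lumps in a cluster of $b$ have distance $r$ and relative velocity $w\gtrsim1/\lambda$. Then, up to constants, there is a fast pair at a scale between $\ell_2$ and $r$.

Indeed, join lumps at distance at most $r/\lambda$. The two given lumps belong to different components. If the velocities of the lumps within each of these differ by at most $w/4$, the components form a fast pair. Otherwise repeat the argument inside a component, with $w/4$. This stops after at most $N$ steps.

Let $\kappa=\kappa(p/\lambda)$ be an adapted cutoff, equal to $1$ for $|p|\le2\lambda$ and supported in $|p|\le3\lambda$. Define
$$\langle\Phi\rangle=\kappa\Big(\sum_c\pi_c(x)\,\Phi(t,x_c,p_c)\Big)\kappa.$$

**Condition 3.4.** The real symbol $\Phi$ belongs to $S(\lambda,L)$, and $(L/\lambda)\partial_t\Phi$ obeys the same bounds for $|p|\lesssim\lambda$. Moreover:

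1. For pairs in a cluster of $b$, $\nabla_p^{ij}\Phi=0$ where $|x_{ij}|\le L$ and $|p_{ij}|\le1/\lambda$.
2. Either the time interval has length at most $\lambda^2L$, or every point of $\operatorname{supp}\Phi$ has a fast pair at a scale in $[L,\lambda^2L]$.

Let $\mathcal D_D^\pm(\lambda,\ell,\ell')$ be the region where $D$ is $\ell'$-isolated and
$$|p|\le\lambda,\qquad\ell\le m_D\le2\ell,\qquad\pm M_D\ge1/\lambda.$$
It describes the break-up ($+$) or formation ($-$) of $D$.

**Lemma 3.5.** *There exist $C_1,C_2$ with the following property. Suppose Condition 3.4, $\ell_2\ge\lambda^{C_2}$ and $L\ge\ell_N^2$. Let the dynamics be $(b,\lambda^{C_2})$-admissible on $[t_1,t_2]$. For $|D|=n$ put*
$$\mathcal N_D^\pm(\psi)=\mathcal N\big(\mathcal D_D^\pm(\lambda^{C_1},\ell_n,\ell_{n+1}/\lambda),\ell_n;\psi\big).$$

1. *For solutions $\varphi$ and $\psi$,*
$$\Big|\,\langle\varphi,\langle\Phi\rangle\psi\rangle\big|_{t_1}^{t_2}-\int\langle\varphi,\langle\dot\Phi\rangle\psi\rangle dt\Big|\lesssim\lambda^{-1}+\lambda^{C_2}\sum_D\big(\mathcal N_D^+(\varphi)^{1/2}+\mathcal N_D^-(\psi)^{1/2}\big).$$
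2. *Suppose that $\Phi(t,x,p_c)\ge\Phi(t,x,p)$ whenever $c\le b$ and $x\in X_c$. Suppose also that $\dot\Phi\ge e$, where $e$ has the same symbol bounds as $\dot\Phi$ and is supported in $\operatorname{supp}\Phi$. Then*
$$\langle\varphi,\langle\Phi\rangle\varphi\rangle\big|_{t_1}^{t_2}\ge\int\langle\varphi,\langle e\rangle\varphi\rangle dt-O\Big(\lambda^{-1}+\lambda\sum_D\mathcal N_D^+(\varphi)\Big).$$

*One may omit $D$ if $\Phi$ is independent of $p^D$, or if $m_D\ge L$ on $\operatorname{supp}\Phi$.*

*Proof.* Write $\Phi_c=\Phi(t,x_c,p_c)$ and $A=\sum\pi_c\Phi_c$. Then $A\in S(\lambda,\ell_2)$. By Condition 3.4 (2) and Lemma 3.3, the part $\Omega$ of the support of these symbols where $|p|\lesssim\lambda$ obeys
$$\mathcal N(\Omega,L;\psi)\le\lambda^C.\tag{3.4}$$
We examine the terms of the Heisenberg derivative other than $\langle\dot\Phi\rangle$.

**Step I: The cutoff.** Since $\|\langle x_{ij}\rangle^{-1}A\langle x_{ij}\rangle\|\lesssim\lambda$, the commutators $[V_{ij},\kappa]$ contribute $O(1/\lambda)$ by (3.3) and Lemma 3.2 (2). The jumps and the weak forces contribute $O(\lambda^{2-C_2})$.

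**Step II: The forces.** Let $i,j$ lie in one cluster of $b$. If they belong to the same lump, then $\nabla_p^{ij}\Phi_c=0$. Otherwise $\nabla_p^{ij}\Phi_c$ vanishes unless their lumps have distance $\gtrsim L$ or relative velocity at least $1/\lambda$.

The first case contributes $\lambda^C/L$ by (3.4). In the second, each dyadic distance $r\gtrsim\ell_2$ contributes $\lambda r^{-2}\cdot\lambda^Cr$, by (F) and Lemma 3.3. The sum is $O(\lambda^C/\ell_2)$.

**Step III: Change of lumps.** By independence of the marks,
$$\sum_c\dot\pi_c\Phi_c=\sum_D\dot\theta_D\,\mathbb E[\Phi_{c\vee D}-\Phi_c],\qquad\dot\theta_D=\ell_n^{-1}\chi'(m_D/\ell_n)M_D.$$
On the right, $c$ is generated by the marks other than $D$. A term vanishes if $D$ lies in a larger marked set. Otherwise $D$ is a union of lumps of $c$, and has distance $\gtrsim\ell_{n+1}$ to its companions. Write
$$\Phi_{c\vee D}-\Phi_c=\Delta+O(\ell_n/L),\qquad\Delta=\Phi(t,x_{c\vee D},p_{c\vee D})-\Phi(t,x_{c\vee D},p_c).$$
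By Condition 3.4 (1), $\Delta=0$ unless two lumps in $D$ have relative velocity at least $1/\lambda$.

Put $u=\lambda^{-C_1}$ and split smoothly according to $|M_D|\le2u$, $M_D\ge u$ and $M_D\le-u$. The first part contributes $u\lambda^C$, by (F), Lemma 3.3 and (3.4). This $C$ does not depend on $C_1$, so we can choose $C_1$ to make the contribution $O(1/\lambda)$.

The other parts are $O(\lambda/\ell_n)$ and are supported in $\mathcal D_D^\pm$. By (3.2) and Lemma 3.3, $\mathcal N_D^\pm\le u^{-C}$ for every solution. Thus the terms $O(\ell_n/L)$ are negligible for large $C_2$, and the Cauchy–Schwarz inequality gives (1).

In (2) we have $\Delta\ge0$, and $\dot\theta_D\ge0$ where $M_D\le-u$. The Gårding inequality lets us discard this part and $\langle\dot\Phi-e\rangle$, with an error $u^{-C}/\ell_2$. ∎

## 4 Proof of the Finite Time Results

We prove Theorems 2.3 and 2.5 together, by induction on $b$ from finer to coarser partitions. Thus we assume Theorem 2.5 for all partitions strictly finer than $b$, with a common number $q$ of turns. For the finest partition Theorem 2.3 is vacuous.

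### 4.1 Proof of Theorem 2.3

The dual form of Lemma 3.3 says that, for $e(t)$ localized in $\mathcal R(r,\lambda)$,
$$\Big\|\int U(t',t)e(t)\,dt\Big\|^2\le\lambda^Cr\int\|e(t)\|^2dt.\tag{4.1}$$
This gives the bound on $\|f\|$.

Splitting $I$, we may assume that no jump occurs in its interior. Let $W(t)$ be the product of the later jumps up to time $t$, transported by the free dynamics. A tilde denotes conjugation by $W(t)$.

Index the source by $f^s=f_{s+\tau_0}$, and put $\tau=t-s$. The observables $\tilde P$, $\tilde Y-\tau\tilde P$ and $\tilde J$ are conserved by the free dynamics with jumps. They commute with all potentials except the cross potentials. Also $\tilde P-P=O(\lambda^{-B})$.

**Step I: An expansion.** Let $\lambda_0=\lambda$ and $\lambda_k=\lambda_{k-1}^{C_3}$ for $1\le k\le q$, with $C_3$ large. Obtain $U_k$ from $U$ by truncating the cross potentials at $\tau/\lambda_k$. Put
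$$\vartheta_k=\prod_{\text{cross pairs}}\bar\chi\big(\lambda_k|x_{ij}|/(2\tau)\big).$$
Here $x$ is shifted by the translations in the jumps, a shift $O(\lambda)$, so that jumps produce no commutator terms.

We construct a cutoff $G_k(t)$ that removes all predicted close approaches. It must vanish if
$$|x_{SS'}+t'p_{SS'}|\le25(\tau+t')/\lambda_k\tag{4.2}$$
for some $0\le t'\le\lambda^K$ and some subsets $S,S'$ of different clusters of $b^*$.

With $y=x_{SS'}/\tau$, condition (4.2) implies that the segment $[y,p_{SS'}]$ passes within $25/\lambda_k$ of $0$. For $|p|\lesssim\lambda$, replacing $y$ by $\hat y=y/\langle y/\lambda^2\rangle$ changes such small distances by a factor between $1/2$ and $1$. Choose a cutoff in $(\hat y,p_{SS'})$, varying on the scale $1/\lambda_k$, which is $0$ where the distance is at most $25/\lambda_k$ and $1$ where it exceeds $50/\lambda_k$. Switch it smoothly to $1$ for $|y|\ge\lambda^{K+2}$.

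Let $G_k$ be the product of these cutoffs over $S,S'$, times a cutoff to $|p|\lesssim\lambda$. Each factor is a symbol of order zero in $y$. By dyadic decomposition, the Fourier transform of $G_k$ has mass at most $\lambda_k^C$.

Now $\vartheta_kG_k=G_k$, and the generators of $U$ and $U_k$ agree on $\operatorname{supp}\vartheta_k$. Duhamel's formula gives
$$U(t,t')G_k(t')=\vartheta_k(t)U_k(t,t')G_k(t')-\int_{t'}^tU(t,t'')\dot\vartheta_k(t'')U_k(t'',t')G_k(t')\,dt''.$$
Let $\psi_0(t)\,dt$ be the point mass $f^s$ at $t=s+\tau_0$, and define
$$\psi_k(t)=-\int^t\dot\vartheta_k(t)U_k(t,t')G_k(t')\psi_{k-1}(t')\,dt'.$$
Then $\|\psi_k(t)\|\le\lambda_k^3\|f^s\|/\tau$ for $k\ge1$, and
$$\begin{aligned}U(t,s+\tau_0)f^s={}&\sum_{k=1}^q\int\vartheta_k(t)U_k(t,t')G_k\psi_{k-1}\,dt'\\&+\sum_{k=1}^q\int U(t,t')(1-G_k)\psi_{k-1}\,dt'+\int U(t,t')\psi_q\,dt'.\end{aligned}\tag{4.3}$$
For large $B$, the same formula holds for $U'$, with the same first line and the same $\psi_k$.

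**Step II: Localization.** We claim that $\psi_k(t)$, and the $k$'th term in the first line of (4.3), are localized where
$$|p|\lesssim\lambda,\quad|\tilde P|\ge v/2,\quad|\tilde Y-\tau\tilde P|\le v\tau_0/5,\quad|\tilde J|\le\lambda_k^5,\quad\operatorname{diam}(F\cup F')\lesssim\lambda\tau.\tag{4.4}$$
The first and last bounds follow from Lemma 3.2.

For the others, conjugate $U_k$ with the group generated by the observable in question. Only the cross potentials change, and their derivatives of order $n$ are $O((\lambda_k/\tau)^{1+n})$.

For $\tilde Y-\tau\tilde P$, the $n$'th derivative of the conjugated potential has time integral $O(\lambda_k^{1+n}\log\lambda)$. Hence the $n$-fold commutators with $U_k$ are $O(\lambda_k^{3n})$, and the spectral support moves by at most $\lambda_k^4$. Similarly, the support in $\tilde P$ moves by at most $\lambda_k^4/\tau_0$.

For $\tilde J$, first multiply the cross potentials by $\chi(|\tilde Y|/(\lambda_k\tau))$, which does not affect our vectors. The $n$-fold commutators are then $O(\lambda_k^{4n})$. The same bound holds for the commutators with $G_k$ and $\tau\dot\vartheta_k$ on our vectors. These two operators preserve the other localizations by the calculus. This proves (4.4) for large $B$.

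Since the cross distances are $\gtrsim\tau/\lambda_k$, the vector $\psi_k(t)$ is also localized in $\mathcal R(\tau,\lambda_k^2)$.

**Step III: The uncertainty principle.** We show that
$$\|(1-G_k)\psi_{k-1}\|\le\lambda_{k-1}^C\lambda_k^{-1/2}\|\psi_{k-1}\|,\tag{4.5}$$
with $C$ independent of $C_3$.

Let $\gamma\in SO(d)$ act with generator $\tilde J$. If $|\tilde J|\le\nu$ on $\psi$, then $\gamma\mapsto T\gamma\psi$ is a vector-valued polynomial of degree $O(\nu)$ for any bounded $T$. Therefore
$$\|T\psi\|^2\lesssim\nu^{C}\int\|T\gamma\psi\|^2d\gamma\le\nu^C\Big\|\int\gamma^*T^*T\gamma\,d\gamma\Big\|\,\|\psi\|^2.\tag{4.6}$$

Take $T=(1-G_k)[\Omega]$. Here $\Omega$ is the rotation invariant region given by the first three conditions in (4.4) and by $|\tilde Y\wedge\tilde P|\le v^2\tau/\lambda_k$. The vector $\psi_{k-1}$ is localized in $\Omega$. On $\Omega$ we have $\tilde Y=\tau'\tilde P+O(v\tau/\lambda_k)$, with $\tau'$ comparable to $\tau$.

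For $S,S'$ as in (4.2), the rotated value of $x_{SS'}+t'p_{SS'}$ is
$$\beta\,\gamma(\tilde Y+t'\tilde P)+y_0+t'y_1.$$
Here $\beta\ne0$ depends only on the masses, and $y_0,y_1\in\mathbb R^d$ do not depend on $\gamma$. If the rotated point lies in $\operatorname{supp}(1-G_k)$, then for some $S,S'$ the unit vector $\gamma\tilde P/|\tilde P|$ is within $O(\lambda/\lambda_k)$ of $\operatorname{span}\{y_0,y_1\}$.

Since $d\ge3$, these $\gamma$ have Haar measure $O(\lambda/\lambda_k)$. By covariance of the Weyl quantization, the averaged operator in (4.6) has norm $O(\lambda/\lambda_k+\lambda_k^C/\tau_0)$. This proves (4.5).

**Step IV: Summation.** The vector $\psi_q(t)$ is an integral of products of $q$ consecutive turns relative to $b^*$. In the $k$'th turn, $r=5\tau/\lambda_k$, $G=G_k$, and $\Theta$ is $\tau\lambda_k^{-3}\dot\vartheta_k$ with a momentum cutoff.

The dynamics obtained by joining $U_1,\dots,U_q$ is $(b',\sigma)$-admissible, with $\sigma\gtrsim\lambda^B/\lambda_q^2$. Apply Theorem 2.5 for $b'$, with a large power of $\lambda_q$ as parameter. For any prescribed $C_4$ and large enough $B$ we get
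$$\|\psi_q(t)\|\le\lambda_q^{-C_4}\|f^s\|/\tau.\tag{4.7}$$

It remains to integrate over $s$. Let $e^s(t)$ be localized in $\mathcal R(\tau,\nu)$ and satisfy the second and third conditions in (4.4). Suppose $\|e^s(t)\|\le\epsilon\|f^s\|/\tau$. Those conditions are incompatible for $s,s'$ with $|s-s'|\ge2\tau_0$. Hence
$$\Big\|\int e^s(t)\,ds\Big\|^2\lesssim\tau_0\int\|e^s(t)\|^2ds.$$
Applying (4.1) for each dyadic size of $\tau$, we obtain
$$\Big\|\iint U(t',t)e^s(t)\,dt\,ds\Big\|\le\nu^C\epsilon.$$

By (4.5), the $k$'th term in the second line of (4.3) therefore contributes $\lambda_{k-1}^C\lambda_k^{-1/2}$. For $k=1$ we use (4.1) directly. By (4.7), the last term contributes $\lambda_q^{C-C_4}$.

Choose $C_3$, then $C_4$, and finally $B$. The second line then contributes at most $1/(2\lambda)$, for both $U$ and $U'$. This proves (1).

Under the assumptions of (2), the first line is a $\lambda^B$-ray of age $t$, by (4.4) and the factors $\vartheta_k$. For a single ray, omit the integration over $s$. ∎

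### 4.2 Break-up Produces Rays

Fix an exponent $B_0\ge1$. Call a solution $\varphi$ *$\nu$-free on $I$* if
$$\Big|\int_I\langle\varphi_t,f_t\rangle dt\Big|\lesssim1/\nu$$
for every source of $\nu$-rays of age $\nu^{B_0}$. The next result does not depend on the induction on $b$.

**Proposition 4.1.** *Given $B_0$, there exists $B$ with the following property. Let $\ell\ge\lambda^B$, and let the dynamics be $(b,\lambda^B)$-admissible on $[t_0,t_1+\ell^B]$. Suppose its jumps have $|k|\le\ell^{-B}$, and*
$$\rho(t)\ge\min\{\ell^B,(t-t_0)/\lambda\}.\tag{4.8}$$
*Let $\varphi$ be $\nu$-free on $[t_0+\nu^{B_0}/2,\,t_1+\ell^B]$ for $\lambda\le\nu\le\ell^2$. Then, on the interval $[t_0,t_1]$,*
$$\mathcal N\big(\mathcal D_D^+(\lambda,\ell,\ell^B),\ell;\varphi\big)\le1/\lambda.$$

*Proof.* We use induction on $|D|$. Let $B'$ be the exponent for smaller sets, with $B'=1$ if $|D|=2$. In Steps I and II, $x,p$ stand for $x^D,p^D$. Put
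$$w=\lambda^{-2},\qquad\tau_1=\lambda^6\ell,\qquad\tau_0=\ell^{2B_0}.$$

**Step I: From break-up to radial motion.** For a large constant $A$, let $\Gamma(\tau)=A(w^2+\lambda^2\ell/\tau)$ and
$$\beta(\tau)=\bar\chi(4\lambda M_D)\,\bar\chi(4m_D/\ell)\,\chi\Big(\frac{g_w(p)}{A\lambda^2}\Big)\,\chi\Big(\frac{g_w(p-x/\tau)}{\Gamma(\tau)}\Big).$$
Each factor is nondecreasing under $\partial_\tau+p\cdot\nabla_x$ on the support of the preceding ones. For the last factor, note that $z=p-x/\tau$ has derivative $-z/\tau$, that $z\cdot\nabla g_w(z)\ge g_w(z)$ when $g_w(z)\ge Aw^2$, and that $\Gamma'/\Gamma\ge-1/\tau$.

Define
$$\Phi_0=\ell^{-1}\int_\ell^{\tau_1}1_{[t_0,t_1]}(t-\tau+\ell)\beta(\tau)\,d\tau.$$
Then $\dot\Phi_0\ge e_0^{\rm in}-e_0^{\rm out}$, where
$$e_0^{\rm in}=\ell^{-1}1_{[t_0,t_1]}(t)\beta(\ell),\qquad e_0^{\rm out}=\ell^{-1}1_{[t_0,t_1]}(t-\tau_1+\ell)\beta(\tau_1).$$
We have $\beta(\ell)=1$ near $\mathcal D_D^+$. On $\operatorname{supp}\beta(\tau_1)$ we have $|p-x/\tau_1|\lesssim w$ and $1/\lambda\lesssim|p|\lesssim\lambda$.

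**Step II: From radial motion to rays.** Fix a constant $A_1\gg A$. Consider pairs $(\xi,\eta)$ with $\xi\in X^D$ and $A_1w\le\eta\lesssim w$, such that each $|\xi_{ij}|$ is either $0$ or at least $A_1\eta$.

There is a list of $\lambda^C$ such pairs, with $1/\lambda\lesssim|\xi|\lesssim\lambda$, so that every $p$ from $\operatorname{supp}\beta(\tau_1)$ is within $\eta/10$ of some $\xi$. Indeed, choose $\eta$ in a wide gap among the finitely many numbers $|p_{ij}|$, average the velocities that are much closer than $\eta$, and round to a grid.

Put $\tau=\xi\cdot x/|\xi|^2$ and
$$\Phi_\xi=h(\tau)\,\chi\Big(\frac{g_w(p-\xi)}{\eta^2}\Big)\chi\Big(\frac{|x-\tau\xi|}{3\eta\tau}\Big)\chi\Big(\frac{4(t-\tau-t_1)}\tau\Big)\chi\Big(\frac{4(t_0-t+\tau)}\tau\Big).$$
Here $h$ rises from $0$ to $1$ on $[\tau_1/4,4\tau_1]$, with $h'\gtrsim1/\tau_1$ on $[\tau_1/2,2\tau_1]$. It falls back to $0$ on $[\tau_0,1.01\tau_0]$.

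On the support, $|p-\xi|\le2.1\eta$ and $\dot\tau=1+O(1/\lambda)$. Thus the last three factors are nondecreasing along the free flow. It follows that $\dot\Phi_\xi\ge e_\xi^{\rm in}-e_\xi^{\rm out}$, where these terms come from the rising and falling parts of $h$. By construction,
$$e_0^{\rm out}\lesssim\lambda^6\sum_\xi e_\xi^{\rm in}.\tag{4.9}$$
On $\operatorname{supp}\Phi_\xi$, particles with $\xi_i\ne\xi_j$ have distance $\gtrsim\eta\tau$, and
$$t_0+\tau/2\le t\le t_1+2\tau.\tag{4.10}$$

Let $F$ be a level set of $i\mapsto\xi_i$ on which $|\xi_i|$ is largest, and let $F'=D\setminus F$. Then $|\xi_{FF'}|\gtrsim|\xi|$. Put $\Pi=\chi(|J|/\ell^{3/2})$. On $\operatorname{supp}e_\xi^{\rm in}$ we have $|Y||P|\lesssim\lambda^8\ell$, so $\Pi$ acts there as the identity.

**Step III: Quantization.** Multiply all these symbols by
$$\zeta=\prod_k\bar\chi(8|x_k-x_D|/\ell^B),$$
where $k$ runs over the companions of $D$. Let $\Lambda$ be a large power of $\lambda$, and use the lumps of Subsection 3.4 with parameter $\Lambda$. Put $\lambda'=\Lambda^{C_1+2}$ and choose
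$$\ell_2=\lambda'^{B'}\Lambda^{C_2},\qquad\ell_{n+1}=\ell_n^{B'+1}.$$
These are fixed powers of $\lambda$. For large $B$, the induction hypothesis with parameter $\lambda'$ gives $\mathcal N_{D'}^+(\varphi)\le\Lambda^{-2}$ on $[t_0,t_1+3\tau_0]$, for all $D'\subsetneq D$.

After division by $\lambda^C$, the symbol $\zeta\Phi_0$ satisfies Condition 3.4 with $L=\ell/\Lambda$. The same is true for each of the $O(\log\lambda)$ dyadic pieces of $\zeta\Phi_\xi$, with $L$ of order $\tau/\Lambda$. Lemma 3.1 (3) gives the monotonicity required in Lemma 3.5 (2). Only proper subsets of $D$ occur in its error term. The boundary terms vanish, and $\dot\zeta$ contributes at most $\Lambda^C\tau_0/\ell^B$.

We apply this inequality to $\varphi$ for $\zeta\Phi_0$, and to $\Pi\varphi$ for $\zeta\Phi_\xi$. The latter requires a comment, since $\Pi\varphi$ is not a solution.

The operator $\Pi$ is an average of rotations against a measure of bounded mass, decaying rapidly beyond angles of order $\ell^{-3/2}$. These rotations translate $F$ and $F'$ rigidly, by much less than their separation. They therefore preserve, up to a slight enlargement, all the regions and weights used in the proof of Lemma 3.5. All its bounds on time integrals hold for $\Pi\varphi$.

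There are two new terms. First, on $\operatorname{supp}\zeta\Phi_\xi$ every cross force is $O(\lambda^C/\tau^2)$. For weak pairs this follows from (4.8) and (4.10). Hence the commutator of $\Pi$ with the potential is $O(\lambda^C\ell^{-3/2}/\tau)$ there, and Lemma 3.3 bounds its contribution by $\Lambda^C\ell^{-3/2}$. Second, a jump changes $J$ there by $O(|k||Y|+|y||P|)=O(\lambda^C)$. It contributes $\lambda^C\ell^{-3/2}$.

Combining these inequalities through (4.9) and the Gårding inequality, we obtain
$$\mathcal N(\mathcal D_D^+,\ell;\varphi)\lesssim\lambda^C\Big(\Lambda^{-1}+\Lambda^C\ell^{-1}+\max_\xi\Big|\int\langle\varphi,\Pi\langle\zeta e_\xi^{\rm out}\rangle\Pi\varphi\rangle dt\Big|\Big).\tag{4.11}$$

The vector $f_t=\Pi\langle\zeta e_\xi^{\rm out}\rangle\Pi\varphi_t$ is an $\ell^2$-ray of age $\tau_0$, with $v=|\xi_{FF'}|/2$. By (4.10) it vanishes for $t<t_0+\tau_0/2$. By Lemma 3.3, $\tau_0\int\|f_t\|^2dt\le\Lambda^C$. Since $\varphi$ is $\ell^2$-free, the integral in (4.11) is $O(\Lambda^C\ell^{-2})$. Choosing first $\Lambda$ and then $B$ completes the proof. ∎

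### 4.3 Proof of Theorem 2.5

We prove the theorem for $b$ with $2q+3$ turns. Let $Z_k$ live on $[t_{k-1},t_k]$, and let $Z_j$, $j=q+2$, be the middle turn.

A turn whose interval is shorter than $r/\lambda^2$ is $O(\lambda^{-\infty})$, by finite speed of propagation. We may therefore assume that all intervals have length at least $\lambda^{B-2}$.

**Step I: The middle turn.** Let $r$ be the radius of $Z_j$, let $w=\lambda^{-3}$, and put
$$\Phi=1-\prod\bar\chi\Big(\frac{|(x+(t_j-t)\nabla g_w(p))_{kl}|}{2r}\Big).$$
The product runs over the pairs separated by $a$. Condition 3.4 holds with parameter $\Lambda=\lambda^4$ and $L=r$. Moreover $\dot\Phi=O(w/r)$, so its time integral is $O(\lambda^{-2})$.

Every lump is contained in a cluster of $a$. By Definition 2.4, $\langle\Phi\rangle G_j=0$ at time $t_{j-1}$, and $\Theta_j\langle\Phi\rangle=\Theta_j$ at time $t_j$. For unit vectors $\varphi^0,\psi^0$ we thus have
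$$\langle\varphi^0,Z_{2q+3}\cdots Z_1\psi^0\rangle=\langle\varphi,\langle\Phi\rangle\psi\rangle\big|_{t_{j-1}}^{t_j}.$$
Here $\varphi$ and $\psi$ are the solutions with
$$\varphi_{t_j}=\Theta_j^*Z_{j+1}^*\cdots Z_{2q+3}^*\varphi^0,\qquad\psi_{t_{j-1}}=G_jZ_{j-1}\cdots Z_1\psi^0.$$

By Lemma 3.5 (1), it suffices to choose the lumps so that $\mathcal N_D^+(\varphi)$ and $\mathcal N_D^-(\psi)$ are at most $\Lambda^{-2C_2-2}$. If $b$ is the finest partition there are no sets $D$, and one turn suffices. This starts the induction.

**Step II: The later turns.** Expand $\Theta_j$, $G_{j+1}$ and $\Theta_{j+1}$ into jumps. Then $\varphi$ is an integral, against a measure of mass at most $\lambda^3$, of solutions $\varphi'$ of admissible dynamics on $[t_{j-1},t_{j+1}]$. Their common final value is $Q^*\varphi^0$, where $Q$ is the product of the last $q$ turns.

We claim that there is a fixed $B_0$ such that each $\varphi'$ is $\nu$-free. The claim is for $\nu\ge\lambda$ up to any prescribed power of $\lambda$, provided $B$ is large.

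Take a source of $\nu$-rays of age $\tau_0=\nu^{B_0}$, and let $f$ be the resulting vector at $t_*=t_{j+1}$. We must show that $\|Qf\|\lesssim1/\nu$.

Expand the cutoffs in $Q$ into jumps, with total mass at most $\lambda^{2q}$. Apply Theorem 2.3 (1) with parameter $\nu^{2q+1}$, truncating the cross potentials at $(\tau_0+t-t_*)/\nu^C$. Summing the jumps again gives
$$\|Qf-Q'f\|\le1/\nu,\qquad\|f\|\le\nu^C.$$
Here $Q'$ is the same product of turns for the truncated dynamics. After $t_*$ that dynamics is $(b',\nu^{B_0-C})$-admissible. Since $b'$ is strictly finer than $b$, the induction hypothesis makes $\|Q'\|$ smaller than any prescribed power of $1/\nu$, if $B_0$ is large. This proves the claim.

**Step III: Conclusion.** Let $B'$ be the exponent in Proposition 4.1 for this $B_0$. Take a large power $\lambda'$ of $\Lambda$, and set
$$\ell_2=\lambda'^{B'}\Lambda^{C_2},\qquad\ell_{n+1}=\ell_n^{B'+1}.$$
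For large $B$ the proposition applies to each $\varphi'$, with $[t_0,t_1]$ replaced by $[t_{j-1},t_j]$. It gives $\mathcal N_D^+(\varphi)\lesssim\lambda^6/\lambda'$.

The time-reversed argument, using the first $q$ turns, gives the same bound for $\mathcal N_D^-(\psi)$. This proves Theorem 2.5 for $b$ and completes the induction. ∎

## 5 Asymptotic Completeness

Let $0<\varepsilon\le1/100$, to be fixed in Lemma 5.2. For $t\ge1$, let $U_b$ be the dynamics obtained by truncating the potentials between clusters of $b$ at $t^{1-\varepsilon}$. For large $t_0$ it is $(b,t_0^{1/2})$-admissible after $t_0$, with $\rho(t)=t^{1-\varepsilon}$. If $b$ has one cluster, then $U_b=U$.

Let $\mathcal S_b$ be the closed span of the vectors $\psi$ for which $\lim_{t\to\infty}U_{b'}(1,t)U_b(t,1)\psi$ exists for some $b'$ strictly finer than $b$.

### 5.1 Splitting and Confinement

Let $B$ be the exponent in Theorem 2.3.

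**Lemma 5.1.** *Let $T=\lambda^{B/\varepsilon}$, and let $f$ be a $\lambda$-ray of age $T$ with $\|f\|\le1$. Then*
$$\sup_{t\ge T}\|(U_b-U_{b'})(t,T)f\|\lesssim1/\lambda,\qquad\operatorname{dist}(U_b(1,T)f,\mathcal S_b)\lesssim1/\lambda.$$

*Proof.* Put $\lambda_n=\lambda^{B^n}$, $T_n=T^{B^n}$ and $f_0=f$. Apply Theorem 2.3 successively on $[T_n,T_{n+1}]$. It yields $\lambda_n$-rays $f_n$ of age $T_n$ such that
$$\|U_b(T_{n+1},T_n)f_n-f_{n+1}\|\lesssim1/\lambda_n,\qquad\|(U_b-U_{b'})(t,T_n)f_n\|\le1/\lambda_n$$
on these intervals. After each step we reapply the cutoffs that define a ray, so the constants are uniform in $n$.

Summing the errors gives the first assertion. The vectors $U_b(1,T_n)f_n$ converge. The same estimates, started at $T_n$, show that their limit belongs to $\mathcal S_b$. ∎

**Lemma 5.2.** *There exists $K_0=K_0(N,d)\ge10$ such that, with $\varepsilon=1/(10K_0)$ and $\delta=1-1/(2K_0)$, every $\varphi\perp\mathcal S_b$ satisfies*
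$$1_{\{|x^b|\ge t^\delta\}}U_b(t,1)\varphi\to0.\tag{5.1}$$

*Proof.* Let $\|\varphi\|=1$ and $B_0=3B$. Consider a source of $\nu$-rays of age $\nu^{B_0}$, at times at least $\nu^{B_0}/2$. By Theorem 2.3 (2) it produces, up to an error $1/\nu$, a ray of norm $O(\nu^B)$ at any sufficiently late time. Apply Lemma 5.1 with a much larger parameter. Since $\varphi\perp\mathcal S_b$, the solution $\varphi_t=U_b(t,1)\varphi$ is $\nu$-free at these times, whatever the value of $\varepsilon$.

Let $B'$ be the exponent in Proposition 4.1 for this $B_0$. Put
$$\lambda'=\lambda^{C_1+2},\quad t_0=(\lambda'^{B'}\lambda^{C_2})^2,\quad\ell_2=\lambda^3t_0,\quad\ell_{n+1}=\ell_n^{B'+1}.$$
Choose $K_0$ so that $T=\lambda^{K_0}\ge\lambda\ell_N^{B'+2}$. With $\varepsilon=1/(10K_0)$ we have $\rho(t)\ge t/\lambda$ for $t\le2T$, which gives (4.8). Proposition 4.1 yields $\mathcal N_D^+(\varphi)\le\lambda^{-2}$ on $[t_0,T]$.

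With $w=1/\lambda$ and constants $A_1\gg A\gg1$, let
$$\Phi=\chi\Big(\frac{g_w(p^b)}{Aw^2}\Big)\chi\Big(\frac{|x^b|}{A_1w(t+T)}\Big).$$
Then $\dot\Phi\ge0$, and Lemma 3.5 (2) applies with $L=T/\lambda$. Thus the expectation of $\langle\Phi\rangle$ decreases by at most $O(1/\lambda)$ between $t_0$ and $T$.

A solution with Schwartz initial data is localized at time $t_0$ in $|p|\le\lambda$, $|x|\lesssim\lambda t_0$. There the lumps are the clusters of $b$, and $\langle\Phi\rangle=1$. By density, the expectation in $\varphi_{t_0}$ tends to $1$ as $\lambda\to\infty$. So does the expectation in $\varphi_T$.

Finally, $\|\langle\Phi\rangle\|\le1+o(1)$, and the symbol is supported in $|x^b|\lesssim T/\lambda$. This proves (5.1). ∎

### 5.2 Decoupling

Let $I_b^\varepsilon$ be the truncated intercluster potential. Let $\hat U_b=u_b\otimes U^b$, where $u_b$ is generated by $\frac12p_b^2+I_b^\varepsilon(t,x_b)$.

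**Lemma 5.3.** *If $\varphi$ satisfies (5.1), then $\lim_{t\to\infty}\hat U_b(1,t)U_b(t,1)\varphi$ exists. The same holds with $U_b$ and $\hat U_b$ interchanged.*

*Proof.* We may assume $X^b\ne\{0\}$. Construct $m$ on $X^b$ as in Subsection 3.1, with a fixed $R$. Let $h$ be smooth, convex and nondecreasing, with $h'=1$ at infinity, such that $Q=h\circ m$ vanishes for $|x^b|\le2$.

Put $y=x^b/t^\delta$ and $r=t^\delta Q(y)$. By convexity $Q-y\cdot\nabla Q\le0$, and hence
$$\ddot r=t^{-\delta}z\cdot Q''(y)z+\delta(\delta-1)t^{\delta-2}(Q-y\cdot\nabla Q)\ge0,\qquad z=p^b-\delta x^b/t.$$
For a large constant $A$, define
$$\kappa=\chi\big(g(p/t^\varepsilon)/A\big),\qquad E_1=\chi(t^{1-\delta}\dot r),\qquad E_2=\chi\big(r/(3t^\delta)\big).$$
Then $\dot\kappa\ge0$, $\dot E_1\le0$ and $E_1\dot E_2\ge0$.

Consider in turn the observables $\kappa^2$, $\kappa E_1\kappa$ and $E=\kappa E_1E_2\kappa$, for either dynamics. The errors in their Heisenberg derivatives are integrable:

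- The Gårding and composition errors are $O(t^{3-5\delta+3\varepsilon})$.
- The commutators of the potentials with $E_1$ are $O(t^{1-3\delta}+t^{-1-\delta+2\varepsilon})$.
- The commutators with $\kappa$ contribute $O(T^{-2\varepsilon})$ on $[T,2T]$. For pairs inside a cluster use (3.3) and Lemma 3.2 (2), noting that $\nabla_p^{ij}E_1$ is supported in $|x_{ij}|\gtrsim t^\delta$. For the other pairs use the size of the force.

It follows successively that each of the three signed terms in $\dot E$ has an integrable expectation, uniformly over normalized solutions.

On $\operatorname{supp}E$ we have $|x^b|\lesssim t^\delta$. There the two generators differ by $O(t^{\delta-2+2\varepsilon})$, which is integrable. The Cauchy–Schwarz inequality now shows that $\hat U_b(1,t)EU_b(t,1)$ and its adjoint converge strongly.

If (5.1) holds, then $(1-E)U_b(t,1)\varphi\to0$ by Lemma 3.2. The same applies to $\hat U_b$. ∎

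We recall the standard comparison of $u_b$ with the Dollard phase, cf. [DG, Chapter 3]. We have $\partial^\alpha I_b^\varepsilon=O(t^{-(1-\varepsilon)(1+|\alpha|)})$. For Schwartz data this gives $\|(x_b-tp_b)\psi_t\|=O(t^{2\varepsilon})$, both for $u_b$ and for the evolution generated by $\frac12p_b^2+I_b^\varepsilon(t,tp_b)$. Therefore
$$\|(I_b^\varepsilon(t,x_b)-I_b^\varepsilon(t,tp_b))\psi_t\|\lesssim\|\nabla I_b^\varepsilon\|_\infty\|(x_b-tp_b)\psi_t\|+t\|\nabla^2I_b^\varepsilon\|_\infty\lesssim t^{-2+4\varepsilon}.$$
So the wave operator between these two evolutions exists and is unitary. For almost every $\xi\in X_b$, we have $I_b^\varepsilon(t,t\xi)=I_b(t,t\xi)$ for large $t$.

Together with Lemma 5.3, this shows that $\operatorname{s-lim}U_b(1,t)U_b^{\rm D}(t)$ exists on $L^2(X_b)\otimes\mathcal Z^b$. Its range consists exactly of the vectors satisfying (5.1).

### 5.3 Proof of Theorem 1.4

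We show by induction on $b$ that the limits
$$\Omega_a^b=\operatorname*{s-lim}_{t\to\infty}U_b(1,t)U_a^{\rm D}(t)\quad\text{on }L^2(X_a)\otimes\mathcal Z^a,\qquad a\le b,$$
exist, and that their ranges span $L^2(X)$. Existence for $a=b$ was just proved.

Let $a<b$. Split one cluster of $b$ into $F$ and $F'$, so that the resulting partition satisfies $a\le b'$. Let $\phi\in\mathcal Z^a$. Let $f$ have Fourier transform in $C_c^\infty(X_a)$, supported where $P\ne0$ and the cluster velocities are distinct. Such products span a dense subspace.

The $n$'th moments of $Y-TP$ and $J$ in $U_a^{\rm D}(T)(f\otimes\phi)$ are $O(\log^nT)$. By Lemma 3.2 and the definition of $\mathcal Z^a$, this vector is within $o(1)$ of a $T^{\varepsilon/B}$-ray of age $T$. Lemma 5.1 gives
$$\sup_{t\ge T}\|(U_b-U_{b'})(t,T)U_a^{\rm D}(T)(f\otimes\phi)\|\to0\quad\text{as }T\to\infty.$$
Hence the existence of $\Omega_a^{b'}$ implies that of $\Omega_a^b$.

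The operators $\Omega_a^b$ are isometries. Their ranges are orthogonal, since the limiting distributions of $x/t$ live on disjoint sets. The sum of the ranges is therefore closed. It contains $\mathcal S_b$ by the induction hypothesis, and it contains $\mathcal S_b^\perp$ by Lemma 5.2. This completes the induction. The partition with one cluster gives the theorem. ∎

### 5.4 Proof of Theorem 1.3

It remains to show that $\mathcal Z^a=\mathcal H^a_{\rm pp}$. Eigenvectors of $U^a(1,0)$ have relatively compact orbits, so $\mathcal H^a_{\rm pp}\subset\mathcal Z^a$.

For the converse we use the following result of [MS], in the form recalled in [Sk, Subsection 2.1]. Its hypotheses follow from Conditions 1.1 and 1.2. The set of eigenvalues and thresholds of $U^a(1,0)$ is closed and countable. If $\psi$ has spectral support away from this set and $s>1/2$, then
$$\int_0^\infty\|\langle x^a\rangle^{-s}U^a(t,0)\psi\|^2dt<\infty.$$

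Taking $s=1/(2\delta)$, we find
$$\liminf_{t\to\infty}\|1_{\{|x^a|\le t^\delta\}}U^a(t,0)\psi\|=0.$$
By unitarity, $\psi\perp\mathcal Z^a$. Such $\psi$ are dense in $(\mathcal H^a_{\rm pp})^\perp$, so $\mathcal Z^a\subset\mathcal H^a_{\rm pp}$. ∎
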